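\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathbf e}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Spec}{\operatorname{Spec}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The optimal frequency condition for monotone potentials]{Localization for monotone quasi-periodic Schr\"odinger operators on $\Z^d$ under the optimal frequency condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization and exponential dynamical localization, at small hopping and for all phases, for Schr\"odinger operators on $\Z^d$ with H\"older monotone quasi-periodic potentials, whenever an explicit arithmetic quantity $B(\omega)$ is finite. This covers all Brjuno frequencies. For bounded H\"older continuous monotone potentials, $B(\omega)<\infty$ is also necessary for exponential dynamical localization. When $d\geq2$ it can fail for frequencies without exponential resonances. Small hopping is needed as well: for almost every frequency, dynamical localization breaks down at large hopping if $d\geq3$, and Anderson localization can break down at some phase if $d\geq5$.
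\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the operators
\begin{equation}\label{model}
H(\theta)=\varepsilon\Delta+v(\theta+x\cdot\omega)\delta_{x,y},\qquad x,y\in\Z^d,
\end{equation}
on $\ell^2(\Z^d)$. Here $\varepsilon>0$, $\theta\in\R$, $\omega\in\R^d$, and $\Delta$ is the adjacency matrix of $\Z^d$. We write $|x|$ for the $\ell^1$ norm, $o$ for the origin, $\{\e_x\}$ for the standard basis, $\{t\}$ for the fractional part and $\|t\|_\T=\operatorname{dist}(t,\Z)$. The function $v$ is $1$-periodic, and two classes of such functions will appear.
\begin{itemize}
\item[({\bf HM})] \emph{H\"older monotone}: $v$ is finite on $(0,1)$, $v(0)\in[-\infty,+\infty)$, and for some $L>0$, $\alpha\geq1$,
$$v(\theta_2)-v(\theta_1)\geq L(\theta_2-\theta_1)^\alpha,\qquad 0\leq\theta_1<\theta_2<1.$$
\item[({\bf BLM})] \emph{Bounded Lipschitz monotone}: $v$ is HM with $\alpha=1$, and is bounded and continuous on $[0,1)$. The basic example is $v(\theta)=\{\theta\}$.
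\end{itemize}
A phase is \emph{admissible} if all $v(\theta+x\cdot\omega)$ are finite. Anderson localization means that there is a basis of exponentially decaying eigenfunctions. We say that $H(\theta)$ has \emph{exponential dynamical localization} (EDL) if for some $C,\mu>0$,
\begin{equation}\label{EDL}
\sup_{t\in\R}|\langle e^{itH(\theta)}\e_x,\e_y\rangle|\leq Ce^{-\mu|x-y|},\qquad x,y\in\Z^d.
\end{equation}

The subject began with the Maryland model $v(\theta)=\tan\pi\theta$, which is localized for all $\varepsilon$ at Diophantine frequencies \cite{GFP82,FP84,Sim85}, and with the KAM constructions of \cite{BLS83,Pos83}. For $d=1$ the theory is non-perturbative. Jitomirskaya--Kachkovskiy \cite{JK19} and Kachkovskiy \cite{Kac19} proved localization at all couplings for almost every phase. By \cite{JK24}, the spectrum is localized wherever the Lyapunov exponent exceeds
$$\beta(\omega)=\limsup_{|x|\to\infty}\frac1{|x|}\ln\frac1{\|x\cdot\omega\|_\T}.$$
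Recent one-dimensional work treats flat pieces \cite{JLS26}, long-range hopping \cite{Cao26} and spectral gaps \cite{JS26}. For $d\geq2$, after the unbounded case \cite{KPS22}, Cao--Shi--Zhang \cite{CSZ25} obtained Anderson localization and EDL at all admissible phases for Lipschitz monotone $v$, Diophantine $\omega$ and small $\varepsilon$. Independently, Kachkovskiy--Parnovski--Shterenberg \cite{KPS25} treated HM potentials under the condition
\begin{equation}\label{KPS}
\|x\cdot\omega\|_\T\geq e^{-C|x|^{s}}\ \ (x\neq o)\quad\text{for some }s<1.
\end{equation}
To our knowledge this is the weakest condition available for general monotone potentials in $d\geq2$. The later papers \cite{CSW26} on power-law hopping and \cite{KPS26} on Cantor spectrum are also perturbative.

Two questions remain: for which frequencies does the theorem of \cite{CSZ25} hold, and does it hold for all $\varepsilon$? We answer the first in every dimension, and the second negatively for $d\geq3$.

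\subsection{Main results}
An \emph{animal} is a finite connected subset of $\Z^d$ containing $o$. Define
\begin{equation}\label{B}
B(\omega)=\sup_{A\text{ animal}}\ \frac1{\#A}\sum_{x\in A\setminus\{o\}}\ln\frac1{\|x\cdot\omega\|_\T}\ \in[\ln2,+\infty].
\end{equation}

\begin{thm}\label{main}
Let $v$ be HM and $B(\omega)<\infty$. Put $K=64d\,e^{832\alpha B(\omega)}$. For $0<\varepsilon<LK^{-4}$ and every admissible $\theta$, the following hold.
\begin{enumerate}
\item $H(\theta)$ has an orthonormal eigenbasis $\{\psi_x\}_{x\in\Z^d}$, with eigenvalues $E_x$, such that for all $x,y$,
$$|\psi_x(y)|\leq(K\varepsilon/L)^{|x-y|},\qquad |E_x-E_y|\geq\tfrac12|v(\theta+x\cdot\omega)-v(\theta+y\cdot\omega)|.$$
\item $\sup_{t}|\langle e^{itH(\theta)}\e_x,\e_y\rangle|\leq2(2K\varepsilon/L)^{|x-y|}$ for all $x,y$.
\end{enumerate}
\end{thm}

\begin{thm}\label{nec}
Let $v$ be real-valued, nondecreasing and uniformly H\"older continuous on $[0,1)$. If $H(\theta)$ has EDL for one $\varepsilon>0$ and one $\theta$, then $B(\omega)<\infty$.
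\end{thm}

The next proposition locates our condition among the classical ones. Let $\Omega(r)=\max_{0<|x|\leq r}\ln(1/\|x\cdot\omega\|_\T)$. Recall that an irrational number with continued fraction denominators $q_k$ is a \emph{Brjuno number} if $\sum_kq_k^{-1}\ln q_{k+1}<\infty$.

\begin{prop}\label{arith}
\begin{enumerate}
\item $\beta(\omega)\leq B(\omega)\leq\ln2+2\int_1^\infty\Omega(r)r^{-2}\,dr$.
\item If $d=1$, then $B(\omega)<\infty$ if and only if $\beta(\omega)<\infty$.
\item Let $d\geq2$ and let $\omega_1$ be irrational. For almost every $(\omega_2,\dots,\omega_d)$, we have $\beta(\omega)=\beta(\omega_1)$, and $B(\omega)<\infty$ if and only if $\omega_1$ is a Brjuno number.
\end{enumerate}
\end{prop}

\begin{cor}\label{cor}
Let $v$ be BLM and uniformly H\"older continuous on $[0,1)$, for instance $v(\theta)=\{\theta\}$. The following are equivalent:
\begin{enumerate}
\item $B(\omega)<\infty$;
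\item Anderson localization and EDL hold for all small $\varepsilon$ and all $\theta$;
\item EDL holds for some $\varepsilon>0$ and some $\theta$.
\end{enumerate}
For every $d\geq2$ there are frequencies with $\beta(\omega)=0$ for which all three fail.
\end{cor}

For the last sentence, take $\ln q_{k+1}\asymp q_k/k$ in Proposition \ref{arith}(3). So $\beta$, which governs the one-dimensional theory, does not govern EDL in higher dimensions. The Brjuno condition is sharp here, as it is in Yoccoz's theorem on linearization \cite{Yoc95}.

We now turn to large hopping. Almost every $\omega$ is Diophantine, so Theorem \ref{main} applies to it when $\varepsilon$ is small.

\begin{thm}\label{large}
Let $d\geq3$. For almost every $\omega$ and every $v$ in the BLM class there is $\varepsilon_*>0$ such that for all $\varepsilon\geq\varepsilon_*$ and all $\theta$:
\begin{enumerate}
\item at $E=\inf\Spec H(\theta)$, the equation $H(\theta)u=Eu$ has a solution with $\frac14\leq|u(x)|\leq1$ on $\Z^d$;
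\item $\sup_t\sum_x|x|^m|\langle e^{itH(\theta)}\e_o,\e_x\rangle|^2=\infty$ for every $m>d$.
\end{enumerate}
\end{thm}

\begin{thm}\label{noAL}
Let $d\geq5$. For almost every $\omega$ there is $v$ in the BLM class such that, for $\varepsilon=1$, the operator $H(0)$ has a simple eigenvalue whose eigenfunction does not decay exponentially. In particular, Anderson localization fails for $H(0)$.
\end{thm}

\begin{rem}
Theorem \ref{main} contains Theorems 1.1 and 1.2 of \cite{CSZ25}. It strictly enlarges the class \eqref{KPS}: take $\ln q_{k+1}\asymp q_k/k^2$ in Proposition \ref{arith}(3). It also replaces the bound $\varepsilon^{(1-\delta)|x-y|}$ of \cite{KPS25} by $(C\varepsilon)^{|x-y|}$. If $\|x\cdot\omega\|_\T\geq\gamma|x|^{-\tau}$ for $x\ne o$, then $B(\omega)\leq\ln2+2\ln(1/\gamma)+2\tau$, so the threshold for $\varepsilon$ is a power of $\gamma$.
\end{rem}

\begin{rem}
Our negative results come from the edge of the spectrum. They do not decide whether the spectrum is pure point for almost every phase, either when $B(\omega)=\infty$ or when $\varepsilon$ is large. We make no claim of necessity for unbounded $v$. Large hopping in $d=2$ also remains open, but see Remark \ref{rate}.
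\end{rem}

\subsection{Main new ingredients of the proof}
\subsubsection{Level spacing and a continuity argument}
We replace $\Z^d$ by a cyclic quotient, on which the gaps between eigenvalues can be compared directly with those of the potential. The dimension count behind this is a cyclic form of the interlacing arguments in \cite{JK19,Kac19,KPS25,Cao26}. Homotopy in $\varepsilon$ was used in \cite{CSW26} to identify eigenvalue branches. Here it replaces the multi-scale induction altogether: we show that a weak decay bound for all eigenvectors implies a stronger one. The tool is a weighted estimate in the style of Combes--Thomas \cite{CT73} and Agmon \cite{Agm82}, with a weight that is flat near resonant sites. The cost of flattening is controlled by $B(\omega)$, a deterministic analogue of the greedy lattice animal constant of \cite{CGGK93}.

\subsubsection{Positivity at the edge of the spectrum}
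EDL produces a positive, exponentially decaying ground state. Its translates are test functions of small energy at resonant sites. Hadamard's inequality, applied along a spanning tree, limits how many of these an animal can carry.

\subsubsection{Extended ground states}
For smooth small potentials, quasi-periodic ground states were constructed by Kozlov \cite{Koz83}. To allow jumps, we follow the function $(h-z)^{-1}1$, the landscape function of \cite{FM12}, as $z$ approaches the spectrum. We combine a bound on its variation in $\theta$ with its H\"older regularity in $x$.

\subsection{Some notation}
We write $x\sim y$ for neighbors and $t^+=\max(t,0)$. The variation of a $1$-periodic function over the circle is $\Var f$. Positive constants $C,c$ may change from line to line.

\subsection{Organization of the paper}
The cyclic model is analyzed in \S\ref{cyc}, and Theorem \ref{main} is deduced in \S\ref{loc}. Theorem \ref{nec} is proved in \S\ref{necs}, Proposition \ref{arith} in \S\ref{ar}, and Theorems \ref{large} and \ref{noAL} in \S\ref{lg}.

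\section{The cyclic model}\label{cyc}
Consider a connected Cayley graph of $\Z/q\Z=\{0,\dots,q-1\}$ with $2d$ distinct nonzero generators $\pm p_1,\dots,\pm p_d$. Let $\Delta_q$ be its adjacency matrix and $\rho$ its distance. At most $(2d)^n$ vertices lie at distance $n$ from a given one. Fix $V_0<V_1<\dots<V_{q-1}$ and let
$$H=\varepsilon\Delta_q+\operatorname{diag}(V_j).$$
Denote its eigenvalues by $\lambda_0\leq\dots\leq\lambda_{q-1}$. Choose real orthonormal eigenvectors $\psi_j$ with $\psi_j(j)\geq0$, and let $U$ be the matrix with columns $\psi_j$.

\subsection{Level spacing}
\begin{lem}\label{space}
The eigenvalues are simple for every $\varepsilon$. If $\|U-I\|\leq\frac12$, then $|\lambda_j-\lambda_k|\geq\frac12|V_j-V_k|$ for all $j,k$.
\end{lem}
\begin{proof}
Let $(Sf)(i+1)=f(i)$ be the cyclic shift, which commutes with $\Delta_q$. Fix $0\le j\leq q-2$. The requirements
$$f(q-1)=0,\qquad f\in\operatorname{span}(\psi_j,\dots,\psi_{q-1}),\qquad Sf\in\operatorname{span}(\psi_0,\dots,\psi_{j+1})$$
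amount to $1+j+(q-j-2)=q-1$ linear conditions. Some real unit vector $f$ therefore satisfies them, and
$$\lambda_{j+1}-\lambda_j\geq\langle Sf,HSf\rangle-\langle f,Hf\rangle=\sum_{i=0}^{q-2}(V_{i+1}-V_i)f(i)^2>0.$$
Suppose that $\|U-I\|\leq\frac12$. Since $U^*f$ vanishes at $i<j$, we have $\sum_{i<j}f(i)^2\leq\frac14$. Since $U^*Sf$ vanishes at $i>j+1$, we have $\sum_{i>j}f(i)^2\leq\frac14$. Hence $f(j)^2\geq\frac12$ and $\lambda_{j+1}-\lambda_j\geq\frac12(V_{j+1}-V_j)$. Now sum over consecutive indices.
\end{proof}

\subsection{Decay of eigenvectors}
\begin{prop}\label{finite}
Suppose that for every connected set $A$ of vertices and every $x\in A$,
\begin{equation}\label{anim}
\sum_{y\in A\setminus\{x\}}\Big(\ln\frac1{|V_y-V_x|}\Big)^+\leq b\,\#A.
\end{equation}
Let $K=64d\,e^{32b}$ and $0<\varepsilon_1<K^{-4}$. For all $\varepsilon\in[0,\varepsilon_1]$ and all $x,y$, we have $|\lambda_x-\lambda_y|\geq\frac12|V_x-V_y|$ and
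\begin{equation}\label{strong}
|\psi_x(y)|\leq(K\varepsilon_1)^{\rho(x,y)}.
\end{equation}
\end{prop}
\begin{proof}
Put $a=\ln(1/\varepsilon_1)$, and consider the weaker bound
\begin{equation}\label{weak}
|\psi_x(y)|\leq e^{-\frac34a\rho(x,y)}\quad\text{for all }x,y.
\end{equation}
By simplicity of the spectrum, each $|\psi_x(y)|$ is continuous in $\varepsilon$. The set of $\varepsilon\in[0,\varepsilon_1]$ at which \eqref{strong} holds is thus closed, and it contains $0$. Since $K\varepsilon_1<e^{-3a/4}$, the bound \eqref{weak} holds in a neighborhood of this set. It therefore suffices to show that \eqref{weak} implies \eqref{strong} and the eigenvalue bound.

Assume \eqref{weak}. The choice of $\varepsilon_1$ gives
\begin{equation}\label{sum}
\sum_{n\geq1}(2d)^ne^{-an/2}\leq10^{-3}.
\end{equation}
So the off-diagonal absolute row and column sums of $U$ are at most $10^{-3}$, and $\psi_x(x)\geq\psi_x(x)^2\geq1-10^{-3}$. Schur's test yields $\|U-I\|\leq\frac12$, and Lemma \ref{space} gives the eigenvalue bound.

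\smallskip
\emph{Step 1: the weight.} Fix $x$, and put $w(y)=(\ln(1/|V_y-V_x|))^+$ for $y\neq x$. For an edge $e$, let $\rho(y,e)$ be the distance from $y$ to the nearer endpoint, and define
$$\hat w(e)=\max_{y\neq x}\Big(w(y)-\frac a4\rho(y,e)\Big)\geq0,\qquad c(e)=\big(a-\ln(16d)-\hat w(e)\big)^+.$$
Let $\phi(z)$ be the minimum of the cost $\sum c(e)$ over paths from $x$ to $z$. Then $\phi(z)\leq a\rho(x,z)$. For an edge $e=zz'$ we have $|\phi(z)-\phi(z')|\leq c(e)$, so
\begin{equation}\label{edge}
\varepsilon|1-e^{\phi(z)-\phi(z')}|\leq e^{-a}(e^{c(e)}-1)\leq\frac{e^{-\hat w(e)}}{16d}.
\end{equation}

\emph{Step 2: the weighted estimate.} Let $f=e^\phi\psi_x$. The eigenvalue equation gives
$$(H-\lambda_x)f(z)=\varepsilon\sum_{z'\sim z}(1-e^{\phi(z)-\phi(z')})f(z').$$
For $y\neq x$ we have $|\lambda_y-\lambda_x|^{-1}\leq2e^{w(y)}$ and $w(y)-\hat w(zz')\leq\frac a4\rho(y,z)$. By \eqref{weak} and \eqref{edge},
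$$|\langle f,\psi_y\rangle|=\frac{|\langle(H-\lambda_x)f,\psi_y\rangle|}{|\lambda_y-\lambda_x|}\leq\frac1{8d}\sum_ze^{-\frac a2\rho(y,z)}\sum_{z'\sim z}|f(z')|.$$
Schur's test and \eqref{sum} now give $(\sum_{y\neq x}\langle f,\psi_y\rangle^2)^{1/2}\leq\frac12\|f\|$. Moreover,
$$0\leq\langle f,\psi_x\rangle=\sum_ze^{\phi(z)}\psi_x(z)^2\leq\sum_ze^{-\frac a2\rho(x,z)}\leq2.$$
Hence $\|f\|\leq4$, and $|\psi_x(z)|\leq4e^{-\phi(z)}$.

\smallskip
\emph{Step 3: a lower bound for the weight.} Let $z\neq x$, and take a self-avoiding path from $x$ to $z$ of minimal cost. Label each of its edges $e$ by a vertex $y$ attaining the maximum in $\hat w(e)$. Since $\hat w(e)\geq0$, this vertex satisfies $\rho(y,e)\leq4w(y)/a$.

Cut the path into pieces as follows. The first piece runs from the first edge to the last edge with the same label $y_1$. The second runs from the next edge to the last edge with its label $y_2$, and so on. The $y_i$ are distinct. We claim that the endpoints of the $i$-th piece are joined by a walk through $y_i$ whose length $n_i$ satisfies
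\begin{equation}\label{piece}
\text{cost of the $i$-th piece}\ \geq(a-\ln(16d))n_i-16w(y_i).
\end{equation}
\begin{itemize}
\item If $w(y_i)<a/4$, the first and last edges of the piece contain $y_i$. By self-avoidance the piece has one or two edges, each with $\hat w(e)=w(y_i)$. Take the piece itself as the walk.
\item If $w(y_i)\geq a/4$, both endpoints are within $4w(y_i)/a+1\leq8w(y_i)/a$ of $y_i$. We may take $n_i\leq16w(y_i)/a$, and then the right side of \eqref{piece} is nonpositive.
\end{itemize}
Together these walks form a walk from $x$ to $z$ of length $n\geq\rho(x,z)$. It visits every $y_i$ and at most $2n$ vertices. By \eqref{anim}, $\sum_iw(y_i)\leq2bn$. Since $a>\ln(16d)+32b$, we obtain
$$\phi(z)\geq(a-\ln(16d)-32b)\rho(x,z).$$
Step 2 gives $|\psi_x(z)|\leq4(16d\,e^{32b}\varepsilon_1)^{\rho(x,z)}\leq(K\varepsilon_1)^{\rho(x,z)}$.
\end{proof}

\section{Localization}\label{loc}
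Assume that $B=B(\omega)<\infty$. In particular, $x\cdot\omega\notin\Z$ for $x\neq o$.

\subsection{Rational approximation}
For a prime $q$, choose $p\in\Z^d$ with $|p_i/q-\omega_i|\leq1/q$ for all $i$. For each fixed $x\neq o$ we have $x\cdot p\not\equiv0\pmod q$ once $q$ is large. So for large $q$ the residues $\pm p_i$ define a graph as in \S\ref{cyc}.

\begin{lem}\label{rat}
If $q$ is large, every connected set $A\ni0$ of this graph satisfies
$$\sum_{j\in A\setminus\{0\}}\ln\frac1{\|j/q\|_\T}\leq13B\,\#A.$$
\end{lem}
\begin{proof}
Lifting a spanning tree gives an animal $\tilde A$ which $x\mapsto x\cdot p\bmod q$ maps bijectively onto $A$. Put $s(x)=\|x\cdot p/q\|_\T$, so that $s\geq1/q$ on $\tilde A\setminus\{o\}$. A depth-first traversal lists the points of $\tilde A$ in a nearest-neighbor sequence which starts at $o$ and has fewer than $2\#A$ terms. Cut it into consecutive blocks of $\ell=\lfloor\sqrt q\rfloor$ terms, the last one possibly shorter. Their point sets $A_0,\dots,A_k$ are connected, $k\leq2\#A/\ell$, and $\sum_i\#A_i\leq2\#A$.

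Let $x_i$ minimize $s$ on $A_i$, so that $x_0=o$. For $x\in A_i\setminus\{x_i\}$ we have $x\neq o$ and
$$\|(x-x_i)\cdot\omega\|_\T\leq2s(x)+q^{-1/2}\leq3s(x)^{1/2}.$$
Since $\|\cdot\|_\T\leq\frac12$, this implies $s(x)\geq\|(x-x_i)\cdot\omega\|_\T^6$. Each $A_i-x_i$ is an animal, so these points contribute at most $12B\,\#A$ in total. The points $x_i\neq o$ contribute at most $k\ln q$, which is at most $B\,\#A$ for large $q$.
\end{proof}

\subsection{Anderson localization}
We prove Theorem \ref{main}. Dividing by $L$, we may assume $L=1$. Take $\theta\in[0,1)$ and put $s_x=\{\theta+x\cdot\omega\}$. If some $s_x$ vanishes, we translate the lattice so that $\theta=0$. Let $j_q(x)\in\{0,\dots,q-1\}$ be the residue of $\lfloor q\theta\rfloor+x\cdot p$. Then $j_q(x)/q\to s_x$ for each $x$ as $q\to\infty$.

Given $R$, choose a prime $q=q(R)>R$ so large that Lemma \ref{rat} applies and there is an increasing piecewise linear bijection $g$ of $[0,1]$, with all slopes at least $\frac12$, such that
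$$g(j_q(x)/q)=s_x\quad\text{for }|x|\leq R.$$
Linear interpolation gives such a $g$, because the $s_x$ are distinct. Set $V_j=v(g(j/q))$, except that $V_0=V_1-1$ if $v(0)=-\infty$. In that case admissibility ensures $j_q(x)\neq0$ for $|x|\leq R$. Thus $V_j$ is increasing, $V_{j_q(x)}=v(s_x)$ for $|x|\leq R$, and
$$|V_j-V_k|\geq\Big(\frac{|j-k|}{2q}\Big)^\alpha\geq\Big\|\frac{j-k}q\Big\|_\T^{2\alpha}.$$
By Lemma \ref{rat} and translation invariance of the graph, \eqref{anim} holds with $b=26\alpha B$. We apply Proposition \ref{finite} with $\varepsilon_1=\varepsilon$.

For fixed $x,y$ and large $R$, we have $\rho(j_q(x),j_q(y))=|x-y|$ and $|\lambda_{j_q(x)}-v(s_x)|\leq2d\varepsilon$. Along a diagonal subsequence of $R\to\infty$, the limits
$$\psi_x(y)=\lim\psi_{j_q(x)}(j_q(y)),\qquad E_x=\lim\lambda_{j_q(x)}$$
exist for all $x,y$. They satisfy $H(\theta)\psi_x=E_x\psi_x$ and both bounds in Theorem \ref{main}(1). The uniform bound \eqref{strong} gives $\|\psi_x\|=1$, and the equation shows that $\psi_x$ lies in the domain of $H(\theta)$. The $E_x$ are distinct, so the $\psi_x$ are orthonormal. As after \eqref{sum}, the matrix with columns $\psi_x$ is within $\frac12$ of the identity in norm. It is therefore onto, and the system is complete.

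\subsection{Exponential dynamical localization}
Let $\kappa=K\varepsilon<K^{-3}$. For $m\in\Z$,
$$\sum_{n\in\Z}\kappa^{|n|+|m-n|}=\Big(|m|+1+\frac{2\kappa^2}{1-\kappa^2}\Big)\kappa^{|m|}\leq(1+3\kappa^2)(2\kappa)^{|m|}.$$
Taking the product over the coordinates gives
$$|\langle e^{itH(\theta)}\e_x,\e_y\rangle|\leq\sum_z|\psi_z(x)\psi_z(y)|\leq(1+3\kappa^2)^d(2\kappa)^{|x-y|}\leq2(2\kappa)^{|x-y|}.$$
This completes the proof of Theorem \ref{main}.\qed

\section{Necessity of the frequency condition}\label{necs}
Conjugation by $(-1)^{|x|}$ changes the sign of $\Delta$. From now on we therefore work with operators $h=-\varepsilon\Delta+W$, with $W$ bounded. We use two standard facts. First, if $h\geq E$, then $k_t=e^{-t(h-E)}$ has nonnegative entries and
\begin{equation}\label{poisson}
k_t=\int_\R\frac{t}{\pi(t^2+s^2)}\,e^{is(h-E)}\,ds,\qquad t>0.
\end{equation}
Second, if $u>0$ and $F$ is real and finitely supported, the ground state representation reads
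\begin{equation}\label{gsr}
\langle F,(h-E)F\rangle=\sum_x\frac{(h-E)u(x)}{u(x)}F(x)^2+\varepsilon\sum_{\text{edges }xy}u(x)u(y)\Big(\frac{F(x)}{u(x)}-\frac{F(y)}{u(y)}\Big)^2.
\end{equation}
It extends to $F\in\ell^2$ if the ratios $u(x)/u(y)$, $x\sim y$, are bounded.

We now assume the hypotheses of Theorem \ref{nec}. Let $\sigma$ be a H\"older exponent of $v$, let $\mu$ be the rate in \eqref{EDL}, and put $s_y=\{y\cdot\omega\}$. Since $v$ jumps downward at the integers,
\begin{equation}\label{one}
v(t+y\cdot\omega)\leq v(t)+Cs_y^\sigma\qquad(t\in\R,\ y\in\Z^d).
\end{equation}

\subsection{A localized ground state}
Let $h=-\varepsilon\Delta+v(\theta+x\cdot\omega)$ and $E=\inf\Spec h$.

\begin{lem}\label{gs}
There are a pointwise limit $W$ of translates of the potential and a solution of $(-\varepsilon\Delta+W)\psi=E\psi$ such that, for some $\Lambda>1$,
$$\psi(o)=1,\qquad0<\psi(x)\leq Ce^{-\mu|x|},\qquad\psi(y)\leq\Lambda\psi(x)\ \text{ for }x\sim y.$$
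\end{lem}
\begin{proof}
By \eqref{EDL} and \eqref{poisson}, $k_t(x,y)\leq Ce^{-\mu|x-y|}$ for all $t>0$. Also $k_t(x,y)\leq m_t:=\sup_xk_t(x,x)$, because $k_t$ is positive semidefinite. Schur's test gives
$$1=\|k_t\|\leq\sum_y\min(m_t,Ce^{-\mu|y|}),$$
so $\inf_tm_t>0$. Choose $x_n$ with $k_n(x_n,x_n)\geq c>0$. Along a subsequence, the potential translated by $x_n$ converges pointwise to some $W$.

The operator $h_*=-\varepsilon\Delta+W$ is a strong limit of translates of $h$. Thus $h_*\geq E$, and $k_t^*=e^{-t(h_*-E)}$ obeys the same exponential bound. Since $k_t(x,x)$ is nonincreasing in $t$, we have $k_t^*(o,o)\geq c$ for all $t$. As $t\to\infty$, $k_t^*\e_o$ converges to a nonzero nonnegative element of $\ker(h_*-E)$, which we normalize to get $\psi$. The equation gives $\varepsilon\psi(y)\leq(W(x)-E)\psi(x)$ for $x\sim y$. This proves the remaining assertions.
\end{proof}

Let $Q(F)=\langle F,(h_*-E)F\rangle$. By \eqref{one}, $W(x+y)\leq W(x)+Cs_y^\sigma$, and hence
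\begin{equation}\label{trans}
Q(F(\cdot-y))\leq Q(F)+Cs_y^\sigma\|F\|^2.
\end{equation}

\begin{lem}\label{exp}
There is $C_0$ such that $\|y\cdot\omega\|_\T\geq e^{-C_0|y|}$ for all $y\neq o$.
\end{lem}
\begin{proof}
Let $F=\psi(\cdot-y)$, so that $Q(F)\leq Cs_y^\sigma$ by \eqref{trans}. The ratio $F/\psi$ equals $\psi(-y)$ at $o$ and $1/\psi(y)$ at $y$. For large $|y|$ these values differ by at least $1$. So on some edge of a shortest path from $o$ to $y$, the ratio changes by at least $1/|y|$. On that path $\psi\geq\Lambda^{-|y|}$, and \eqref{gsr} gives
$$Cs_y^\sigma\geq\varepsilon\Lambda^{-2|y|}|y|^{-2}.$$
Applying this to $\pm y$ proves the claim for large $|y|$. Applying it to large multiples of $y$ shows that $y\cdot\omega\notin\Z$ for every $y\neq o$. We then enlarge $C_0$.
\end{proof}

\subsection{Proof of Theorem \ref{nec}}
Let $A$ be an animal and $A'=A\setminus\{o\}$. Fix a spanning tree of $A$ rooted at $o$, and let $\pi x$ be the parent of $x\in A'$. For $F$ with $F(o)=0$, put
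$$(TF)(x)=F(x)-\frac{\psi(x)}{\psi(\pi x)}F(\pi x),\qquad x\in A'.$$
As a map on $\R^{A'}$, $T$ is triangular with unit diagonal when $A'$ is ordered by depth. Keeping only the edges of the tree in \eqref{gsr}, we get
\begin{equation}\label{tree}
Q(F)\geq\varepsilon\Lambda^{-1}\|TF\|^2.
\end{equation}

The numbers $s_x$, $x\in A$, are distinct, and $s_o=0$. For $y\in A'$, let $r_y$ be the distance from $y$ to $\{x\in A:s_x<s_y\}$. If $x$ realizes this distance, then $s_y\geq\|(y-x)\cdot\omega\|_\T\geq e^{-C_0r_y}$ by Lemma \ref{exp}. Define
$$F_y(x)=\psi(x-y)\mathbf 1_{\{|x-y|<r_y\}}.$$
Since $(h_*-E)\psi=0$, we have $Q(\psi\mathbf 1_{\{|x|<r\}})=Q(\psi\mathbf 1_{\{|x|\geq r\}})\leq Ce^{-\mu r}$. By \eqref{trans},
$$Q(F_y)\leq C(s_y^\sigma+e^{-\mu r_y})\leq Cs_y^c,$$
with constants independent of $A$.

Now $F_y(y)=1$, and $F_y(x)=0$ for $x\in A$ with $s_x<s_y$; in particular $F_y(o)=0$. So the matrix $(F_y(x))_{x,y\in A'}$ is triangular with unit diagonal when $A'$ is ordered by $s_x$. Hadamard's inequality and \eqref{tree} give
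$$1=\big(\det(TF_y)_{y\in A'}\big)^2\leq\prod_{y\in A'}\|TF_y\|^2\leq\prod_{y\in A'}Cs_y^c.$$
Thus $\sum_{y\in A'}\ln(1/s_y)\leq C\,\#A$. The same holds for $-A$, and $\|y\cdot\omega\|_\T=\min(s_y,s_{-y})$. Hence $B(\omega)\leq2C$.\qed

\begin{rem}\label{rate}
For $d\geq2$ and fixed $v$ and $\varepsilon$ as in Theorem \ref{nec}, any rate $\mu$ in \eqref{EDL} must tend to $0$ as $\omega\to0$, however large $C$ is allowed to be. So the threshold in Theorem \ref{main}, or in \cite{CSZ25}, cannot be uniform over Diophantine frequencies.

Indeed, fix a large even $n$, and $\eta\in(0,1)$ with $v(\eta)\leq v(0)+2d\varepsilon/n$. In Lemma \ref{gs} we may assume $\theta+x_j\cdot\omega\to\theta_0\bmod1$ along the chosen subsequence. If $0<|\omega|<\eta/(4n)$, then $W\leq v(\eta)$ within distance $2n$ of the hyperplane $\Pi=\{\theta_0+x\cdot\omega=\eta/2\}$. Since $E\geq v(0)-2d\varepsilon$, in that slab we have $\frac1{2d}\Delta\psi\leq(1+\frac1n)\psi$. Iterate this $n$ times and use the local limit theorem for simple random walk. For $x$ within distance $n$ of $\Pi$, and $|y|\leq\sqrt n$ with $|y|$ even, we get $\psi(x)\geq c_dn^{-d/2}\psi(x+y)$. Following a line in $\Pi$ to infinity in steps of length comparable to $\sqrt n$ yields $\mu\leq C_dn^{-1/2}\ln n$.
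\end{rem}

\section{The arithmetic of $B(\omega)$}\label{ar}
We prove Proposition \ref{arith}. For an irrational $\xi$ with denominators $q_k$, recall that $\|q_k\xi\|_\T\leq1/q_{k+1}$, and that $\|n\xi\|_\T\geq1/(2q_{k+1})$ for $0<n<q_{k+1}$.

\subsection{General bounds}
A shortest path from $o$ to $x$ is an animal with $|x|+1$ points, so $\beta\leq B$. Next let $A$ be an animal with $n$ points, ordered as $y_0=o,y_1,\dots,y_{n-1}$ by increasing $\|y\cdot\omega\|_\T$. A closed walk of length at most $2n$ visits all of them. So two of $y_0,\dots,y_j$ are within distance $2n/(j+1)$, which gives $2\|y_j\cdot\omega\|_\T\geq e^{-\Omega(2n/(j+1))}$ for $j\geq1$. Therefore
$$\sum_{j=1}^{n-1}\ln\frac1{\|y_j\cdot\omega\|_\T}\leq n\ln2+\int_0^n\Omega(2n/s)\,ds=n\ln2+2n\int_2^\infty\frac{\Omega(r)}{r^2}\,dr.$$
This proves (1).

For (2), let $d=1$ and $\beta(\omega)<\infty$, so that $\ln q_{k+1}\leq Cq_k$. Given $n$, choose $k$ with $q_k\leq n<q_{k+1}$. Split $\{1,\dots,n\}$ into at most $2n/q_k$ blocks of at most $q_k$ consecutive integers. Within a block the points $x\omega$ are $1/(2q_k)$-separated modulo $1$. The block thus contributes at most
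$$\ln(2q_{k+1})+\sum_{1\leq j<q_k}\ln(4q_k/j)\leq C'q_k$$
to $\sum_{x=1}^n\ln(1/\|x\omega\|_\T)$. Animals in $\Z$ are intervals, so $B(\omega)\leq2C'$.

\subsection{The Brjuno condition}
Let $d\geq2$ and $\tau=d+1$, and let $q_k$ be the denominators of $\omega_1$. By the Borel--Cantelli lemma, for almost every $(\omega_2,\dots,\omega_d)$ there is $c>0$ with
\begin{equation}\label{dio}
\|x\cdot\omega\|_\T\geq c|x|^{-\tau}\quad\text{whenever }(x_2,\dots,x_d)\neq0.
\end{equation}
Then $\beta(\omega)=\beta(\omega_1)$, and $\Omega(r)\leq C\ln(2r)+\ln(2q_{k+1})$ for $q_k\leq r<q_{k+1}$. If $\omega_1$ is a Brjuno number, (1) gives $B(\omega)<\infty$.

Suppose that $\omega_1$ is not a Brjuno number. The indices with $q_{k+1}<q_k^4$ contribute a finite amount to the Brjuno sum. List the remaining pairs $(q_k,q_{k+1})$ as $(m_i,M_i)$, $i\geq1$, discarding finitely many so that $M_1$ is large. Then
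$$M_i\geq m_i^4,\qquad m_{i+1}\geq M_i,\qquad\|m_i\omega_1\|_\T\leq M_i^{-1},\qquad\sum_i\frac{\ln M_i}{m_i}=\infty.$$
Put $\eta_i=M_i^{-1/(4\tau)}$, $J_i=\lfloor M_i^{1/2}\rfloor$ and $\ell_i=J_im_i\in[\frac12M_i^{1/2},M_i^{3/4}]$.

By \eqref{dio}, the first continued fraction denominator of $\omega_2$ exceeding $2/\eta_i$ is at most $C\eta_i^{-\tau}$. Hence the points $n\omega_2$, $0\leq n\leq CM_i^{1/4}$, are $\eta_i$-dense modulo $1$.

Call the first coordinate direction horizontal and the second vertical. We define an operation $O_i$ on horizontal lattice segments of length at least $M_i$.
\begin{itemize}
\item Cut from the segment as many consecutive pieces of length $\ell_i$ as possible. The remainder is a fraction at most $M_i^{-1/4}$ of its length.
\item Shift each piece vertically by at most $CM_i^{1/4}$, so that its left endpoint $y$ satisfies $\|y\cdot\omega\|_\T\leq\eta_i$. Join both endpoints to their former positions by vertical segments.
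\item Split each shifted piece into $J_i$ segments of length $m_i$, said to be of generation $i$.
\end{itemize}
Since $J_i/M_i\leq\eta_i$, the left endpoint $y$ of a segment of generation $i$ satisfies $\|y\cdot\omega\|_\T\leq2\eta_i$.

Fix $N$, and start from the horizontal segment of length $n\geq M_N$ with left endpoint $o$. Apply $O_N$, then apply $O_{N-1}$ to every segment of generation $N$, and continue down to $O_1$. Each operation replaces a segment by a walk with the same endpoints. The result is a walk from $o$ which visits the endpoints of the segments of all generations. It has $n$ horizontal steps, and at most $Cn\sum_iM_i^{-1/4}$ vertical ones. Its range $A$ is therefore an animal with $\#A\leq Cn$, where $C$ does not depend on $N$.

The segments of generation $i$ have total length at least $n\prod_j(1-M_j^{-1/4})\geq n/2$, and their left endpoints have distinct first coordinates. So $A\setminus\{o\}$ contains at least $n/(4m_i)$ points with $\|y\cdot\omega\|_\T\leq2\eta_i$. Since $M_{j+1}\geq M_j^4$, any such point satisfies
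$$\ln\frac1{\|y\cdot\omega\|_\T}\geq\frac{\ln M_i}{8\tau}\geq\frac1{16\tau}\sum_{j\leq i}\ln M_j.$$
Using the largest such $i\leq N$ for each point and summing over $A$, we obtain $B(\omega)\geq c\sum_{i\leq N}m_i^{-1}\ln M_i$. Letting $N\to\infty$ proves (3).\qed

\section{The large hopping case}\label{lg}
Throughout this section $d\geq3$. After dividing by $\varepsilon$ and changing the sign of $\Delta$, we study
$$h(\theta)=-\Delta+V(\theta+x\cdot\omega),$$
where $V$ is $1$-periodic, right-continuous and of bounded variation. This includes $V=v/\varepsilon$ with $v$ in the BLM class.

\subsection{Preliminaries}
Let $D_R$ be the discrepancy of the points $x\cdot\omega\bmod1$, $x\in\{1,\dots,R\}^d$. The Erd\H os--Tur\'an inequality \cite[Chapter 2]{KN74} gives
$$D_R\leq CR^{-d}+C\sum_{n\leq R^d}\frac1n\prod_{i=1}^d\min\Big(1,\frac1{R\|n\omega_i\|_\T}\Big).$$
For $R\geq2$, the integral of the right side over $\omega\in[0,1]^d$ is $O(R^{-d}\ln^{d+1}R)$. So for almost every $\omega$ we have $D_R\leq CR^{-5/2}$ whenever $R$ is a power of $2$. Fix such an $\omega$ with $x\cdot\omega\notin\Z$ for $x\neq o$. Koksma's inequality \cite[Chapter 2]{KN74} gives, for these $R$ and all $\theta$,
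\begin{equation}\label{koksma}
\Big|R^{-d}\sum_{x\in\{1,\dots,R\}^d}f(\theta+x\cdot\omega)-\int_0^1f\Big|\leq CR^{-5/2}\Var f.
\end{equation}

For $u:\Z^d\to[\Lambda^{-1},1]$, consider the Markov kernel
$$P_u(x,y)=\frac{u(x)u(y)}{m(x)}\mathbf 1_{\{|x-y|\leq1\}},\qquad m(x)=u(x)\sum_{|y-x|\leq1}u(y).$$
Its conductances are comparable to those of the lazy simple random walk. Delmotte's Gaussian and H\"older estimates \cite[Theorem 1.7 and Proposition 4.1]{Del99} therefore apply. They give $C,\nu>0$, depending only on $\Lambda$ and $d$, such that for bounded $f$ and $n\geq1$,
\begin{gather}
|P_u^nf(x)-P_u^nf(y)|\leq C\big(|x-y|/\sqrt n\big)^\nu\|f\|_\infty,\label{holder}\\
C^{-1}(1+|x-y|)^{2-d}\leq\sum_{j\geq0}P_u^j(x,y)\leq C(1+|x-y|)^{2-d}.\label{green}
\end{gather}
We also use the identity
\begin{equation}\label{doob}
(h-z)(uf)-f\,(h-z)u=\frac mu\,(f-P_uf).
\end{equation}

By right-continuity and density of the orbit, each $h(\theta)$ is a strong limit of translates of any other. So $E_0=E_0(V)=\inf\Spec h(\theta)$ does not depend on $\theta$. For $z<E_0$, the entries of $G_z^\theta=(h(\theta)-z)^{-1}$ are positive and right-continuous in $\theta$. By the Combes--Thomas estimate they decay exponentially, uniformly in $\theta$ and locally uniformly in $z$. Define
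$$u_z(\theta)=\sum_yG_z^\theta(o,y),\qquad T(z)=\sup_\theta u_z(\theta).$$
For fixed $\theta$, we identify a periodic function $f$ with the sequence $f(\theta+x\cdot\omega)$. Then $u_z$ is the unique bounded solution of $(h(\theta)-z)u_z=1$. It is right-continuous and bounded away from zero. The resolvent identity
\begin{equation}\label{res}
u_{z'}=u_z+(z'-z)G_z^\theta u_{z'}
\end{equation}
shows that $u_z$ is increasing in $z$, and that $T$ is continuous. Schur's test gives $T(z)\geq(E_0-z)^{-1}$.

\begin{lem}\label{var}
$\Var u_z\leq T(z)^2\Var V$.
\end{lem}
\begin{proof}
The resolvent identity gives
$$|u_z(\theta+\delta)-u_z(\theta)|\leq T(z)\sum_yG_z^\theta(o,y)\,|V(\theta+\delta+y\cdot\omega)-V(\theta+y\cdot\omega)|.$$
Integrate in $\theta$, substitute $\theta\mapsto\theta-y\cdot\omega$, and use $G_z^{\theta-y\cdot\omega}(o,y)=G_z^\theta(o,-y)$. We get
$$\int_0^1|u_z(\theta+\delta)-u_z(\theta)|\,d\theta\leq T(z)^2\int_0^1|V(\theta+\delta)-V(\theta)|\,d\theta\leq T(z)^2|\delta|\Var V.$$
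For a right-continuous function, this bounds the variation as claimed.
\end{proof}

\subsection{Extended ground states}
We call $V$ \emph{$\Lambda$-extended} if there is a $1$-periodic $u:\R\to[\Lambda^{-1},1]$ with $h(\theta)u=E_0u$ for all $\theta$.

\begin{prop}\label{crit}
For $\Lambda\geq2$ and $M>0$ there is $T_0=T_0(\Lambda,M,\omega)$ with the following property. Suppose that $\Var V\leq M$, and that for some $z_0<E_0$,
$$T(z_0)\geq T_0,\qquad\sup u_{z_0}\leq\tfrac12\Lambda\inf u_{z_0}.$$
Then $V$ is $\Lambda$-extended.
\end{prop}
\begin{proof}
Choose $z_k\uparrow E_0$ with $T_k:=T(z_k)=2^kT(z_0)$, and write $u_k=u_{z_k}$. Suppose that
\begin{equation}\label{ind}
\sup u_k\leq\Lambda\inf u_k.
\end{equation}
Then $w=u_{k+1}/u_k$ takes values in $[1,2\Lambda]$. We claim that
\begin{equation}\label{flat}
\|w-2\|_\infty\leq CT_k^{-c},
\end{equation}
with $C,c$ depending only on $\Lambda,M,\omega$.

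By \eqref{res}, $u_{k+1}\geq(z_{k+1}-z_k)(\inf u_{k+1})u_k$. Taking infima gives $z_{k+1}-z_k\leq1/\inf u_k\leq\Lambda/T_k$. Hence
$$|(h-z_k)u_{k+1}-w\,(h-z_k)u_k|=|1+(z_{k+1}-z_k)u_{k+1}-w|\leq2\Lambda.$$
Fix $\theta$ and let $P=P_{u_k/T_k}$. By \eqref{doob}, $\|w-Pw\|_\infty\leq2\Lambda^2/T_k$. So $\|w-P^nw\|_\infty\leq2\Lambda^2n/T_k$, and \eqref{holder} gives
$$|w(\theta+x\cdot\omega)-w(\theta)|\leq C(|x|/\sqrt n)^\nu+Cn/T_k.$$
On the other hand, Lemma \ref{var} and \eqref{ind} give
$$\Var w\leq\frac{\Var u_{k+1}}{\inf u_k}+\frac{T_{k+1}\Var u_k}{(\inf u_k)^2}\leq6M\Lambda^2T_k.$$
Take $n=\lceil T_k^{0.9}\rceil$, and let $R\in[T_k^{0.44},2T_k^{0.44}]$ be a power of $2$. Averaging over $x\in\{1,\dots,R\}^d$ and using \eqref{koksma}, we obtain
$$\Big|w(\theta)-\int_0^1w\Big|\leq C\big(T_k^{-0.01\nu}+T_k^{-0.1}\big)\quad\text{for all }\theta.$$
Since $T_{k+1}=2T_k$, we have $\inf w\leq2\leq\sup w$. This proves \eqref{flat}.

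By \eqref{flat}, the ratio $\sup u_k/\inf u_k$ grows at step $k$ by a factor at most $1+C'T_k^{-c}$. If $T_0$ is large, the product of these factors is at most $2$. So \eqref{ind} and \eqref{flat} hold for all $k$, by induction. Consequently $u_k/T_k$ converges uniformly to a function $u$ with values in $[\Lambda^{-1},1]$. Letting $k\to\infty$ in $(h-z_k)(u_k/T_k)=1/T_k$ gives $hu=E_0u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $T_0=T_0(4,1,\omega)$ and $z_0=-2d-1/(2T_0)$. For large $\varepsilon$, the function $V=v/\varepsilon$ satisfies $\Var V\leq1$ and $\|V\|_\infty\leq1/(8T_0)$. Then $z_0<E_0$, and
$$\frac3{8T_0}\leq(h-z_0)1\leq\frac5{8T_0}.$$
Applying $G_{z_0}^\theta$ gives $\frac85T_0\leq u_{z_0}\leq\frac83T_0$. By Proposition \ref{crit}, $V$ is $4$-extended, which proves (1).

Suppose that the supremum in (2) is finite for some $m>d$, and let $k_t=e^{-t(h(\theta)-E_0)}$. By \eqref{poisson} and Minkowski's inequality, $\sum_x|x|^mk_t(o,x)^2$ is bounded in $t$. By the Cauchy--Schwarz inequality, $\sum_{|x|>R}k_t(o,x)\to0$ as $R\to\infty$, uniformly in $t$. However, $\sum_xk_t(o,x)u(x)=u(o)\geq\frac14$. So $\psi=\lim_{t\to\infty}k_t\e_o$ is a nonzero $\ell^2$ solution of $h(\theta)\psi=E_0\psi$. By \eqref{doob}, $\psi/u$ is $P_u$-harmonic. It tends to $0$ at infinity, so it vanishes by the maximum principle. This is a contradiction.
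\end{proof}

\subsection{A slowly decaying eigenfunction}
Let $d\geq5$, and let $V$ be $\Lambda$-extended with ground state $u$. By \eqref{doob} and \eqref{green}, the kernel
$$g^\theta(x,y)=\frac{u(x)u(y)}{m(y)}\sum_{j\geq0}P_u^j(x,y)$$
solves $(h(\theta)-E_0)g^\theta(\cdot,y)=\e_y$. It is comparable to $(1+|x-y|)^{2-d}$, with constants depending only on $\Lambda$ and $d$. For $z<E_0$ we have $g^\theta=G_z^\theta+(E_0-z)G_z^\theta g^\theta\geq G_z^\theta$. Put
$$\kappa_V=\frac1{g^0(o,o)},\qquad\psi_V=\kappa_Vg^0(\cdot,o).$$
Then $\psi_V\in\ell^2(\Z^d)$, because $d\geq5$, and
\begin{equation}\label{defect}
(h(0)-E_0)\psi_V=\kappa_V\e_o,\qquad\psi_V(o)=1.
\end{equation}
We remove the defect $\kappa_V$ by repeatedly lowering $V$ near $\theta=0$. Let $\chi_\delta(\theta)=(1-\{\theta\}/\delta)^+$ for $0<\delta<1$.

\begin{lem}\label{step}
Let $V^\delta=V-\frac12\kappa_V\chi_\delta$. There is $\Lambda'$ such that $V^\delta$ is $\Lambda'$-extended for all small $\delta$. As $\delta\to0$, we have $\kappa_{V^\delta}\to\frac12\kappa_V$, and $\psi_{V^\delta}\to\psi_V$ in $\ell^2$.
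\end{lem}
\begin{proof}
Write $\kappa=\kappa_V$, and fix $z<E_0$. Applying $G_z^\theta$ to $(h-z)u=(E_0-z)u$ gives $u\leq(E_0-z)u_z\leq\Lambda u$. Hence $\sup u_z\leq\Lambda^2\inf u_z$.

Let $W(x)=\frac12\kappa\chi_\delta(\theta+x\cdot\omega)$, and let $S$ be its support. As $\delta\to0$, the minimal distance between points of $S$ tends to infinity, uniformly in $\theta$. For $y\in S$, right-continuity at $0$ gives
$$G_z^\theta(y,y)=G_z^{\theta+y\cdot\omega}(o,o)\leq G_z^0(o,o)+o(1)\leq\kappa^{-1}+o(1).$$
Put $C_1=\kappa\sup_{\theta,x,y}g^\theta(x,y)$, which does not depend on $z$. By the exponential decay of $G_z^\theta$, for $\delta<\delta(z)$ and all $\theta$,
$$\sum_yG_z^\theta(x,y)W(y)\leq\begin{cases}2/3,&x\in S,\\C_1,&x\in\Z^d.\end{cases}$$
The series $\tilde u=\sum_{n\geq0}(G_z^\theta W)^nu_z$ therefore converges. It satisfies
$$(h(\theta)-W-z)\tilde u=1,\qquad u_z\leq\tilde u\leq(1+3C_1)T(z).$$
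By \eqref{gsr}, $z<E_0(V^\delta)$. So $\tilde u$ is the function $u_z$ belonging to $V^\delta$. Since $z<E_0(V)$ was arbitrary and $V^\delta\leq V$, we get $E_0(V^\delta)\to E_0(V)$.

Now take $\Lambda'=2\Lambda^2(1+3C_1)$, and choose $z$ with $T(z)\geq T_0(\Lambda',\Var V+\kappa,\omega)$. Proposition \ref{crit} shows that $V^\delta$ is $\Lambda'$-extended for $\delta<\delta(z)$.

It follows that $\kappa_{V^\delta}\leq C$ and $0<\psi_{V^\delta}(x)\leq C(1+|x|)^{2-d}$, uniformly in small $\delta$. Let $(\kappa',\psi')$ be a pointwise limit of these along a sequence $\delta\to0$. At $\theta=0$, $W$ tends pointwise to $\frac12\kappa\e_o$, so \eqref{defect} gives
$$(h(0)-E_0)\psi'=(\tfrac12\kappa+\kappa')\e_o,\qquad\psi'(o)=1.$$
The function $(\psi'-\psi_V)/u$ is $P_u$-harmonic off $o$, and vanishes at $o$ and at infinity. Hence $\psi'=\psi_V$ and $\kappa'=\frac12\kappa$. Dominated convergence gives convergence in $\ell^2$.
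\end{proof}

\begin{proof}[Proof of Theorem \ref{noAL}]
Start from $V_0(\theta)=L\{\theta\}$, with $L>0$ so small that $V_0$ is $4$-extended. Suppose that an extended $V_n$ has been constructed, and write $\psi_n=\psi_{V_n}$, $\kappa_n=\kappa_{V_n}$. Since $\psi_n$ is comparable to $(1+|x|)^{2-d}$, we can choose $x_n$ with $|x_n|>n$ and $\psi_n(x_n)\geq2|x_n|^{1-d}$. By Lemma \ref{step}, for small $\delta$ the function $V_{n+1}=V_n^\delta$ is extended and satisfies
$$\kappa_{n+1}\leq\tfrac23\kappa_n,\qquad\|\psi_{n+1}-\psi_n\|\leq2^{-n-1}\min_{k\leq n}|x_k|^{1-d}.$$
Then $V_n$ converges uniformly to a bounded function $v$ which is continuous on $[0,1)$. Moreover, $v-V_0$ is nondecreasing on $[0,1)$, so $v$ is in the BLM class.

We have $E_0(V_n)\to E_0(v)$ and $\kappa_n\to0$, and $\psi_n$ converges in $\ell^2$ to some $\psi\geq0$. By \eqref{defect}, $\psi$ is an eigenfunction of $-\Delta+v(x\cdot\omega)$ with eigenvalue $E_0(v)$, and $\psi(o)=1$. The equation forces $\psi>0$, with bounded ratios between neighbors. So the eigenvalue is simple by \eqref{gsr}. Finally, $\psi(x_n)\geq|x_n|^{1-d}$ for all $n$. Thus $(-1)^{|x|}\psi(x)$ is the required eigenfunction of $H(0)$.
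\end{proof}

\end{document}
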